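\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\p}{\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cC}{\mathcal C}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Realizing norm curves and boundary slopes]
{Realizing norm curves and boundary slopes by alternating knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the factors of $A$-polynomials of knots in $S^3$. An irreducible
polynomial $P(l,m)$, not a polynomial in $m$ alone, is such a factor if and
only if the symbol $\{l,m\}$ is torsion on the curve $P=0$. The knot can
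always be taken to be hyperbolic and alternating. It follows that every
centrally symmetric convex rational polygon is, up to scale, the unit ball of
the Culler-Shalen norm of a norm curve of such a knot. In particular, every
rational number is a strict boundary slope of a hyperbolic alternating knot.
We also show that the number of crossings needed to realize a slope
$p/q\neq0$ has order exactly $\log(|p|+|q|)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a knot in $S^3$ with exterior $M$ and crossing number $c(K)$, and
let $(\mu,\lambda)$ be the preferred meridian and longitude. The class
$p\mu+q\lambda$ has slope $p/q\in\Q\cup\{1/0\}$. We write
$\Delta(\gamma,\delta)$ for the absolute value of the intersection number of
$\gamma,\delta\in H_1(\p M,\R)$. The slope of the boundary curves of an
orientable essential surface in $M$ is a {\em boundary slope}. It is
{\em strict} if the surface can be chosen not to be a fibre of a fibration
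over the circle.

Let $X(M)$ be the $SL(2,\C)$-character variety of $M$, and let $I_\gamma$ be
the trace function of $\gamma\in H_1(\p M,\Z)$. A one-dimensional irreducible
component $X_0$ of $X(M)$ is a {\em norm curve} if $I_\gamma$ is non-constant
on $X_0$ for all $\gamma\ne0$. In that case the degree of $I_\gamma^2-4$ on
the smooth projective model of $X_0$ extends to a norm $\|\cdot\|_0$ on
$H_1(\p M,\R)$, the {\em Culler-Shalen norm} \cite{cgls}. Its unit ball is a
polygon whose vertices point in the directions of strict boundary slopes.

An {\em eigenvalue pair} $(l,m)$ of a representation $\rho$ consists of the
eigenvalues of $\rho(\lambda)$ and $\rho(\mu)$ on a common eigenvector. The
{\em $A$-polynomial} $A_K(l,m)$ defines the union of the curves in the Zariski
closure of the set of all eigenvalue pairs in $(\C^*)^2$ \cite{ccgls}. We say
that $X_0$ {\em lies over} a curve $Z\subset(\C^*)^2$ if $Z$ is a component of
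the closure of the set of eigenvalue pairs coming from $X_0$. The curve $Z$
determines the boundary slopes associated to $X_0$, and determines
$\|\cdot\|_0$ up to a constant factor.

Ishikawa, Mattman and Shimokawa \cite{ims1} found relations between the
Culler-Shalen norm and the strict boundary slopes which hold on every norm
curve. Here we consider the converse problem: which curves, norms and slopes
actually occur for knots in $S^3$? The answer turns out to be the same for
hyperbolic alternating knots as for all knots.

For a field $k$, the group $K_2(k)$ is the quotient of $k^*\otimes k^*$ by the
subgroup generated by the elements $z\otimes(1-z)$, and the class of
$l\otimes m$ is the {\em symbol} $\{l,m\}$. Our main result is the following.

\begin{thm}\label{main}
Let $Z\subset(\C^*)^2$ be an irreducible curve on which $m$ is not constant,
and let $P(l,m)$ be its defining polynomial. The following are equivalent.
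\begin{enumerate}
\item The symbol $\{l,m\}$ is a torsion element of $K_2(\C(Z))$.
\item $P$ divides the $A$-polynomial of a knot in $S^3$.
\item There is a hyperbolic alternating knot in $S^3$ whose character variety
has a one-dimensional component which contains an irreducible character and
lies over $Z$.
\end{enumerate}
\end{thm}

That (2) implies (1) is due to Cooper, Culler, Gillet, Long and Shalen
\cite{ccgls}. Guilloux and March\'e \cite{gm}, using an argument of Ghys,
proved that (1) characterizes the factors of $A$-polynomials of arbitrary
$3$-manifolds with torus boundary. Their manifold comes from a bordism
argument, which gives no control of its topology. We start with the same
argument. What is new is the passage to a knot in $S^3$, then to a hyperbolic
alternating knot, and finally to a component of dimension one.

From Theorem~\ref{main} we obtain a complete list of Culler-Shalen norms up to
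scale.

\begin{thm}\label{norms}
Let $\gamma_1,\dots,\gamma_n$ be primitive classes with distinct slopes
$r_1,\dots,r_n\in\Q\cup\{1/0\}$, where $n\geq2$, and let $a_1,\dots,a_n$ be
positive rational numbers. There is a hyperbolic alternating knot in $S^3$
with a norm curve $X_0$ such that the strict boundary slopes associated to the
ideal points of $X_0$ are exactly $r_1,\dots,r_n$, and $\|\gamma\|_0$ is a
constant multiple of $\sum_i a_i\Delta(\gamma,\gamma_i)$.

Hence every centrally symmetric convex polygon with rational vertices is, up
to scale, the unit ball of the Culler-Shalen norm of such a curve.
\end{thm}

\begin{cor}\label{slopes}
Every finite subset of $\Q\cup\{1/0\}$ consists of strict boundary slopes of a
single hyperbolic alternating knot.
\end{cor}

Hatcher and Oertel \cite{ho} realized every rational number as a boundary
slope of a Montesinos knot. They found that alternating Montesinos knots have
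only even integral slopes, and asked whether the same is true of all
alternating knots. Counterexamples were given by Kabaya, using the method of
\cite{ka}, and by Dunfield and Garoufalidis \cite{dg}. Ishikawa, Mattman and
Shimokawa \cite{ims3} then constructed infinite families of alternating knots
in which every denominator occurs. By Corollary~\ref{slopes}, every slope
occurs.

Next we ask how many crossings are needed.

\begin{thm}\label{cross}
\begin{enumerate}
\item For every non-trivial knot $K$ there is a hyperbolic alternating knot
$K'$ with $c(K')\leq60\,c(K)$ such that each irreducible factor of $A_K$ which
involves $l$ divides $A_{K'}$.
\item There are constants $C_1,C_2>0$ with the following property. Let
$p/q\neq0$ be a reduced fraction with $q>0$. Then $p/q$ is a strict boundary
slope of a hyperbolic alternating knot with at most $C_1\log(|p|+q)$
crossings, and every knot with boundary slope $p/q$ has at least
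$C_2\log(|p|+q)$ crossings.
\end{enumerate}
\end{thm}

Applying (1) to a connected sum, we see that any product of distinct
polynomials satisfying Theorem~\ref{main}(1) divides the $A$-polynomial of one
hyperbolic alternating knot. Divisibility of $A$-polynomials under tangle sums
was studied in \cite{ims2}. For the size of the boundary slopes of alternating
knots compared with the crossing number, see \cite{howie,imns}.

Our theorems concern arbitrary components of $X(M)$. They do not say which
curves and norms occur on the component containing the hyperbolic holonomy.

The paper is organized as follows. Section~\ref{secback} collects the results
that we quote. In Section~\ref{secproofs} we introduce local moves on
diagrams which preserve a given representation, and use them to prove the
theorems. Section~\ref{secex} contains examples.

\section{Ideal points, symbols, and alternating diagrams\label{secback}}

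For a link with $h$ components, a representation has an eigenvalue pair at
each component. The Zariski closure of the resulting subset of $(\C^*)^{2h}$
is the {\em eigenvalue variety} of the link.

\begin{thm}[\cite{cgls,bz,ccgls,ti}]\label{char}
\begin{enumerate}
\item The eigenvalue variety of a link with $h$ components has dimension at
most $h$.
\item Let $X_0\subset X(M)$ be an irreducible curve containing an irreducible
character. If some $I_\gamma$ has a pole at an ideal point of $X_0$, then
exactly one slope has finite trace there, and it is a strict boundary slope.
\item If $A_K$ vanishes on the curve $l^qm^p=1$, then $p/q$ is a boundary
slope of $K$.
\item If $A_K$ vanishes on an irreducible curve $Z$, then $\{l,m\}$ is torsion
in $K_2(\C(Z))$.
\end{enumerate}
\end{thm}

The slope in (2) is the one {\em associated} to the ideal point. We need the
following facts about $K_2$, which we write additively. See also
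\cite[Section 4]{ccgls} and \cite{gm}.

\begin{thm}[\cite{bt,ga,mi,sa}]\label{ktheory}
\begin{enumerate}
\item If $k'/k$ is a finite extension, the kernel of $K_2(k)\to K_2(k')$ is
torsion.
\item If $F$ is algebraically closed, then $K_2(F)$ is torsion free and is
isomorphic to the homology $H_2(SL(2,F),\Z)$ of the discrete group $SL(2,F)$.
The class of the torus with holonomies $\diag(l,l^{-1})$ and
$\diag(m,m^{-1})$ corresponds to $\pm2\{l,m\}$.
\item Let $l,m\in\overline\Q(t)^*$. Suppose that at each point of $\CP^1$,
with order of vanishing $v$, the value of $m^{v(l)}l^{-v(m)}$ is a root of
unity. Then $\{l,m\}$ is torsion.
\end{enumerate}
\end{thm}

Part (3) combines Milnor's exact sequence for a rational function field with
$K_2(\overline\Q)=0$.

Finally we recall some facts about diagrams. Shade the regions of a connected
link diagram as a checkerboard. The {\em Tait graph} has a vertex for each
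black region and an edge for each crossing. Relative to the shading there are
two types of crossing, which we call {\em good} and {\em bad}. The two ends of
an edge of the diagram have the same type if and only if the edge passes over
at one end and under at the other. Thus a diagram with no bad crossing is
alternating. A Reidemeister II move creates one crossing of each type.

We call the diagram {\em prime} if its Tait graph has at least two edges, no
loop and no cut vertex. This does not depend on the choice of shading. The
following operations preserve primeness.
\begin{itemize}
\item A Reidemeister II move between two different edges of a region. For one
of the two shadings, this adds two parallel edges between distinct vertices.
\item Replacing a crossing by a row of one or more half twists. This replaces
an edge of the graph by a path or by parallel edges.
\item Drawing a small circle around a crossing. This replaces an edge $uv$ by
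the complete graph on $u$, $v$ and two new vertices, with $uv$ deleted.
\end{itemize}
In the last operation the shading is reversed inside the circle. Hence the
encircled crossing changes type, while the other old crossings do not.
(Encircled tangles appear in this way in \cite{th}.)

We call a knot diagram {\em admissible} if it is prime and alternating, and
its Tait graph has more than two vertices and is not a cycle. The last two
conditions exclude the standard diagrams of the $(2,k)$ torus knots.

\begin{thm}[\cite{me,mt}]\label{menasco}
A knot with an admissible diagram is hyperbolic.
\end{thm}

\section{Proofs\label{secproofs}}

Let $m$ be an indeterminate and let $F$ be an algebraic closure of $\C(m)$.
Put $G=SL(2,F)$ and $x=m+m^{-1}$. Let $\cC\subset G$ be the conjugacy class of
elements of trace $x$. It is closed under inversion.

A {\em colouring} of an oriented link is a representation of its group in $G$
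which sends every meridian into $\cC$. In a diagram, it assigns a colour in
$\cC$ to each arc, so that $b'=a^{-\e}ba^{\e}$ at a crossing of sign $\e$ with
over-colour $a$ and incoming and outgoing under-colours $b$ and $b'$. We call
$\tr(ab)=\tr(ab')$ the {\em trace at the crossing}. The colourings of a
diagram form an affine algebraic set over $F$.

For each component, take the longitude whose linking number with the whole
link is zero, and take its eigenvalue on the $m$-eigenline of the meridian.
The product of these eigenvalues is the {\em weight} of the colouring. It is
unchanged by isotopy, and by adding a split unknot of any colour.

The weight can be computed locally. Choose an $m$-eigenvector for the colour
of each edge, using the same vector on the two over-edges at a crossing. If
$v$ and $v'$ are the vectors on the incoming and outgoing under-edges, define
$\kappa\in F^*$ by
\[
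(m^{-1}a)^{\e}v'=\kappa v .
\]
By the Wirtinger formula for the longitudes, the weight is the product of the
numbers $\kappa$ over all crossings.

If a knot $K$ has a colouring of weight $l$, then $(l,m)$ is the generic point
of an irreducible complex curve on which $A_K$ vanishes. Conversely, every
such curve on which $m$ is not constant arises from a colouring. So our task
is to construct knots with colourings of prescribed weight. The basic tool is
a supply of pairs of colours which satisfy the braid relation.

\begin{lem}\label{conic}
Let $a,b\in\cC$. The set of $g\in\cC$ with $\tr(ga)=1$ is a curve
$\{g_z: z\in F^*\}$ with the following properties.
\begin{enumerate}
\item For all but finitely many $z$, the element $g_z$ carries no eigenline of
$b$ to an eigenline of $b$.
\item If $a$ and $b$ do not commute, then $\tr(g_zb)$ takes each value at most
twice. If they have no common eigenline, it takes every value in $F$.
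\end{enumerate}
\end{lem}

\begin{proof}
In a basis where $a=\diag(m,m^{-1})$, the solutions are
\[
g_z=\begin{pmatrix}\alpha&z\\ \delta/z&\beta\end{pmatrix},\qquad
\alpha=\frac{-m^{-2}}{m-m^{-1}},\quad \beta=\frac{m^2}{m-m^{-1}},\quad
\delta=\alpha\beta-1 .
\]
Here $\alpha$, $\beta$ and $\delta$ are non-zero. For non-zero vectors $v,w$,
\[
\det(g_zv,w)=zv_2w_2-\delta z^{-1}v_1w_1+\alpha v_1w_2-\beta v_2w_1 .
\]
If $v_2w_2=v_1w_1=0$, then $v$ and $w$ lie on different coordinate axes and
the constant term is non-zero. So this function of $z$ is not identically
zero, which proves (1). Part (2) follows from
$\tr(g_zb)=\alpha b_{11}+\beta b_{22}+zb_{21}+\delta z^{-1}b_{12}$.
\end{proof}

Let $\sigma$ denote a positive half twist between two strands oriented in the
same direction. Inserting $\sigma^{\pm3}$ is the classical $t_3$ move
\cite{pr}.

\begin{lem}\label{three}
Suppose two adjacent strands, oriented in the same direction, have colours $a$
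and $b$ with $\tr(ab)=1$. If we insert $\sigma^{3j}$ between them, the
colouring extends with no change elsewhere, and its weight is multiplied by
$(-m^{-6})^j$.
\end{lem}

\begin{proof}
It suffices to treat $j=1$. By the Cayley-Hamilton theorem,
$aba-bab=(\tr(ab)-1)(a-b)=0$ and $(ab)^3=-I$. Hence $baab=-a^{-2}$.

Let $u$ and $v$ be the eigenvectors chosen for $a$ and $b$. Transporting them
with $\kappa=1$, the twist $\sigma$ takes the pair $(a,u),(b,v)$ to
$(b,v),(b^{-1}ab,mb^{-1}u)$. Applying this three times and using $aba=bab$, we
obtain
\[
(a,\;m^2(ab)^{-1}v),\qquad(b,\;m^2(ba)^{-1}u).
\]
The colours are the original ones, so the vectors are $su$ and $s'v$ for some
scalars $s,s'$. Then $ss'u=m^4(baab)^{-1}u=-m^6u$. Restoring the original
vectors multiplies the product of the $\kappa$'s by $(ss')^{-1}=-m^{-6}$.
\end{proof}

We first pass from an arbitrary $3$-manifold to a knot in $S^3$. Realization
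theorems of this kind for finitely generated target groups were proved by
Johnson and Livingston \cite{jl}.

\begin{prop}\label{surgery}
Let $J\cup L$ be a link, where $J$ is a knot and $L$ is a framed link with
$s\geq1$ components. Suppose it has a diagram with $n$ crossings in which $L$
has the blackboard framing. Let $\rho$ be a representation of the link group
in $G$ which kills the framed longitudes of $L$ and has eigenvalue pair
$(l,m)$ on the preferred longitude and meridian of $J$. Then there is a knot
with at most $16n+48s$ crossings which has an irreducible colouring of weight
$l$.
\end{prop}

\begin{proof}
The product of
$\left(\begin{smallmatrix}m&1\\0&1/m\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}m&0\\z&1/m\end{smallmatrix}\right)$ is non-central
and has trace $m^2+m^{-2}+z$. So every non-central element of $G$ is a product
of two elements of $\cC$. It follows that every element of $G$ is a product of
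four.

Replace each component $L_i$ of $L$ by four parallel copies, oriented
alternately. The new exterior is the old one together with pieces
$P_i\times S^1$, where $P_i$ is a disc with four holes and $S^1$ is the framed
longitude. Extend $\rho$ by sending $S^1$ to $I$, and the loops around the
holes to four elements of $\cC$ whose product is the image of the meridian of
$L_i$. This is a colouring of a link with $4s+1$ components and at most $16n$
crossings.

Since the orientations alternate, the preferred longitude of $J$ has linking
number zero with the new link, so $J$ contributes $l$ to the weight. The
framed longitude of a copy of $L_i$ is sent to $I$ and has linking number
$\pm\mathrm{lk}(L_i,J)$ with the new link, the sign depending on the
orientation of the copy. The contributions of the four copies therefore
cancel, and the weight is $l$.

We now join the components. Choose edges of two different components which
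border a common region, and let $b$ and $b'$ be their colours. By
Lemma~\ref{conic}(1) there is $e\in\cC$ with $\tr(be)=1$ which has no common
eigenline with $b'$. By Lemma~\ref{conic}(2) there is $e'\in\cC$ with
$\tr(ee')=\tr(e'b')=1$. Place two small circles coloured $e$ and $e'$ in the
region. Insert $\sigma^{\pm3}$ between each of the pairs $(b,e)$, $(e,e')$ and
$(e',b')$, first adding a curl if the orientations do not agree. This adds at
most $12$ crossings, and it joins the two components and the two circles into
one component.

After $4s$ such steps we have a knot. We have made $12s$ insertions, and we
choose half of them to be positive. By Lemma~\ref{three} the weight is still
$l$. The colouring is irreducible, since two elements of $\cC$ with a common
eigenline have a product of trace $2$ or $x^2-2$, never $1$.
\end{proof}

The next proposition makes the knot alternating. Its second part prepares for
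cutting the dimension down to one.

\begin{prop}\label{alt}
Let $K$ be a non-trivial knot.
\begin{enumerate}
\item There is an admissible knot diagram $D'$ with at most $60\,c(K)$
crossings such that every weight of a colouring of $K$ is the weight of a
colouring of $D'$.
\item Suppose $K$ has an irreducible colouring of weight $l$. Then there is an
admissible knot diagram $D'$ with an irreducible colouring $\rho'$ of weight
$l$ and with the following property. In some Zariski neighbourhood of $\rho'$,
the colourings which have the same trace as $\rho'$ at every crossing lie in
finitely many conjugacy classes.
\end{enumerate}
\end{prop}

\begin{proof}
Start with a coloured diagram of $K$ with $c=c(K)$ crossings. Steps 1 to 4
below only change the link by isotopy and by adding split unknots, so they
preserve the weight.

{\it Step 1: a prime diagram.}
The Tait graph has no loops or bridges, so it has at most $c/2$ blocks. If $v$
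is a cut vertex, there are consecutive edges $vu$ and $vw$ at $v$ which lie in
different blocks. A Reidemeister II move adds two edges from $u$ to $w$ and
reduces the number of blocks. So, with at most $c/2$ such moves, we obtain a
prime diagram with at most $2c$ crossings and at least one bad crossing.

For (2) we make further moves. Let $a_1,\dots,a_c$ be the colours of the arcs
of the original diagram. For each $i<j$, push a thin finger from an edge
coloured $a_i$ over the diagram until it has passed over an edge coloured
$a_j$. This does not change the colours at the existing crossings, and it
creates a good crossing with trace $\tr(a_ia_j)$. In either case call the
resulting prime diagram $D$.

{\it Step 2: circles between the strands.}
Consider a bad crossing of $D$, with sign $\e$, over-colour $a$ and incoming
under-colour $b$. Inside a small disc about it, draw a circle which surrounds
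the crossing, passes twice under the over-strand, and passes twice over the
under-strand. The circle bounds a disc lying between the two strands, so it is
a split unknot. For any $g\in\cC$ we may colour its two arcs $g$ and
$a^{-\e}ga^{\e}$ without changing the colours outside the circle.

The old crossing becomes good, and the four new crossings are bad. We
{\em mark} the two crossings with the over-strand, and we choose $g$ with
$\tr(ga)=1$, so that the marked crossings have trace $1$. At each of the other
two crossings, the over-colour and the outer under-colour form a pair
conjugate to $(g,b)$. Call a crossing {\em generic} if its two under-colours
have no common eigenline. By Lemma~\ref{conic}(1), these two crossings are
generic for all but finitely many choices of $g$.

We do this at every bad crossing of $D$.

{\it Step 3: fingers.}
We allow each circle of Step 2, in turn, to send out a thin finger coloured
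$g$ which passes over the diagram. After leaving its own disc, the finger
stays outside all the discs of Step 2, and it does not cross itself. The
colours of the edges it crosses depend only on the colouring of $D$ and on the
colours of the earlier circles. Choosing the elements $g$ in the same order,
we can by Lemma~\ref{conic}(1) make all the new crossings generic.

For (1) no finger is needed as yet. For (2), we let the finger of each circle
pass over an edge of $D$ whose colour $a'$ does not commute with the colour
$a$ of Step 2. Such an edge exists because the colouring is irreducible. This
creates a good crossing with trace $\tr(ga')$.

Each edge crossed by a finger adds one unmarked bad crossing. In both cases,
by pushing a finger over one more edge if necessary, we arrange that the
number of circles plus the number of unmarked bad crossings is even.

{\it Step 4: circles above the strands.}
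Every unmarked bad crossing is now generic. Around each one, draw a small
circle lying above everything. The circle may be given any colour $e\in\cC$;
the colours inside it are conjugated by $e^{\pm1}$, and those outside are
unchanged. The old crossing becomes good, and so are the two crossings of the
circle with the over-strand. The two crossings with the under-strand are bad,
and we mark them. If $b$ and $b'$ are the under-colours of the old crossing,
Lemma~\ref{conic}(2) lets us choose $e$ with $\tr(eb)=\tr(eb')=1$.

{\it Step 5: twisting.}
We now have a prime diagram of $K$ together with an even number of circles.
The bad crossings are exactly the marked ones, and they have trace $1$. Each
circle has given rise to two marked crossings, one positive and one negative.
Regard these as $\sigma$ and $\sigma^{-1}$, and replace the pair by
\[
(\sigma^{-2},\sigma^{5})\qquad\text{or}\qquad(\sigma^{-5},\sigma^{2}).
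\]
Each exponent changes by a multiple of $3$. So by Lemma~\ref{three} the
colouring extends, and its weight is multiplied by $-m^{-6}$ in the first case
and by $-m^{6}$ in the second. We use each choice for half of the circles, so
that the weight is unchanged.

Each exponent also changes sign, so all the new crossings are good. Exactly
one exponent in each pair becomes even, so each circle is joined to a
component that was present before it was drawn. The result is therefore a
prime alternating diagram $D'$ of a knot. Its Tait graph contains a
subdivision of the complete graph on four vertices with one edge deleted, so
$D'$ is admissible.

For (1), note that $D'$ does not depend on the colouring. A crossing treated
in Step 4 gives $10$ crossings of $D'$, so a bad crossing of $D$ gives
$1+7+20=28$. Step 3 accounts for at most $11$ more. The total is at most
$56c+11\leq60c$.

For (2), let $\rho'$ be the colouring we have built. It is irreducible because
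its image contains that of the original colouring. Take a colouring of $D'$
with the same traces at all crossings. Its traces in the twists of Step 5 are
$1$, so by Lemma~\ref{three} it comes from a colouring of the diagram of Step
4. That is, it is given by a colouring of $D$ together with elements $g$ and
$e$ for the circles. By restricting to a neighbourhood of $\rho'$, we may
assume that the colouring of $D$ is irreducible, and that none of the pairs
$(a,a')$ of Step 3 and $(b,b')$ of Step 4 commutes.

The good crossings of $D$ survive in $D'$, so all the traces $\tr(a_ia_j)$ are
prescribed. Each $\tr(a_ia_ja_k)$ satisfies a monic quadratic equation whose
coefficients are polynomials in these and $x$. Hence there are finitely many
possible characters, and so finitely many colourings of $D$ up to conjugacy.
Fix one. For each $g$ the values $\tr(ga)=1$ and $\tr(ga')$ are prescribed,
and each $e$ satisfies $\tr(eb)=\tr(eb')=1$. By Lemma~\ref{conic}(2) there are
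finitely many choices for these elements.
\end{proof}

\begin{prop}\label{rigid}
Suppose some knot has an irreducible colouring of weight $l$. Then there is a
hyperbolic alternating knot with an irreducible colouring of weight $l$ whose
character is isolated among the characters of colourings.
\end{prop}

\begin{proof}
Take $D'$ and $\rho'$ from Proposition~\ref{alt}(2), and let $K_0$ be the knot
with diagram $D'$. Let $R_0$ be its set of colourings, let $V$ be an
irreducible component of $R_0$ containing $\rho'$, and write $\dim V=d+3$. By
Theorem~\ref{char}(1) the weight takes finitely many values on $R_0$, so it is
equal to $l$ on all of $V$.

The map on $V$ given by the traces at the crossings has a fibre of dimension
$3$ at $\rho'$. Hence there are $d$ crossings whose traces
$\phi_1,\dots,\phi_d$ are algebraically independent on $V$. Beside the $i$-th
of these crossings, put a small unknotted circle $C_i$ around two adjacent
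edges, one incoming and one outgoing. Then $\mathrm{lk}(C_i,K_0)=0$. Let
$\mu_i$ and $\lambda_i$ be the meridian and longitude of $C_i$. Since
$\tr(ab^{-1})=x^2-\tr(ab)$, the trace of $\lambda_i$ is $x^2-\phi_i$.

Consider the dense open subset of $V$ consisting of irreducible colourings
which lie on no other component of $R_0$, and at which the fibre of
$(\phi_1,\dots,\phi_d)$ has dimension $3$. Its image contains a dense open
subset of $F^d$. So it contains a colouring $\rho$ with
\[
\tr\rho(\lambda_i)=\zeta_i+\zeta_i^{-1}\qquad(1\leq i\leq d),
\]
where the $\zeta_i\neq\pm1$ are roots of unity. Choose $N>0$ with
$\zeta_i^N=1$ for all $i$.

We define knots $K_1,\dots,K_d$ inductively. The knot $K_i$ is obtained from
$K_{i-1}$ by the surgery on $C_i$ which kills $\mu_i\lambda_i^{Nj_i}$. This
replaces the $i$-th crossing by a longer row of half twists, and for one sign
of the integer $j_i$ the diagram remains admissible. Let $R_i$ be the set of
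colourings of $K_i$. We regard all the $R_i$ as sets of representations of the
group of $K_0\cup C_1\cup\dots\cup C_d$. Then $\rho\in R_i$ for all $i$. Its
weight as a colouring of $K_i$ is still $l$, since the linking numbers vanish.

We claim that, for all but finitely many $j_i$, the trace of $\lambda_i$ is
constant on each irreducible component of $R_i$. If it is not, then the
eigenvalue pairs $(y,z)$ of $(\lambda_i,\mu_i)$ on $R_i$ are dense in the
curve $zy^{Nj_i}=1$. Suppose this happened for infinitely many $j_i$. Then the
representations of the group of $K_{i-1}\cup C_i$ with $\tr\mu=x$ would have
eigenvalue pairs at $C_i$ dense in $(F^*)^2$. Since $m$ is transcendental over
$\C$, the eigenvalue variety of this two-component link would have dimension
at least $3$. This contradicts Theorem~\ref{char}(1) and proves the claim.

Choose $j_i$ as in the claim, with the sign which keeps the diagram
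admissible. On a component of $R_i$ through $\rho$ we then have
$\tr\lambda_i=\zeta_i+\zeta_i^{-1}$. Thus $\lambda_i^N$ is sent to $I$, and
hence so is $\mu_i$. The component therefore lies in $R_{i-1}$. By induction,
each component of $R_d$ through $\rho$ lies in the fibre of
$(\phi_1,\dots,\phi_d)$ on $V$, so it has dimension at most $3$. The conjugacy
class of $\rho$ has dimension $3$, so its character is isolated. Finally,
$K_d$ is hyperbolic by Theorem~\ref{menasco}.
\end{proof}

\noindent
{\it Proof of Theorem $\ref{main}$.}
Clearly (3) implies (2), and (2) implies (1) by Theorem~\ref{char}(4).

Assume (1). Since $m$ is not constant on $Z$, we can embed $\C(Z)$ in $F$ and
regard $l$ as an element of $F^*$. We begin as in \cite{gm}. By
Theorem~\ref{ktheory}(2), the torus with holonomies $\diag(m,m^{-1})$ and
$\diag(l,l^{-1})$ along a basis $(\mu,\lambda)$ is zero in $H_2(G,\Z)$.
Oriented bordism agrees with homology in dimension two. So this torus bounds a
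compact connected orientable $3$-manifold $W$ over which the representation
extends. Orient $W$ so that $(\mu,\lambda)$ has the usual orientation of a
meridian and longitude.

By the Lickorish-Wallace theorem applied to the filling $W(\mu)$, the manifold
$W$ is obtained from the exterior of a knot $J\subset S^3$, with meridian
$\mu$, by integral surgery on a link $L$. Adding a $\pm1$-framed meridian of
$J$ to $L$ does not change $W$, and it changes the preferred longitude of $J$
by $\pm\mu$. So we may assume that this longitude is $\lambda$, and that $L$
is not empty.

By Propositions~\ref{surgery} and~\ref{rigid}, there is a hyperbolic
alternating knot, with exterior $M$, which has an irreducible colouring of
weight $l$ with isolated character $\chi$. The characters of colourings are
the $F$-points of the generic fibre of $I_\mu\colon X(M)\to\C$. Let $X_0$ be a
component of $X(M)$ having $\chi$ as an $F$-point. Then $I_\mu$ is not
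constant on $X_0$, and its generic fibre has pure dimension $\dim X_0-1$.
Since $\chi$ is isolated, $X_0$ is a curve with generic point $\chi$. The
eigenvalue pair $(l,m)$ of $\chi$ is the generic point of $Z$, so $X_0$ lies
over $Z$.
\qed
\vspace{3mm}

To prove Theorem~\ref{norms} we need a curve with torsion symbol and
prescribed behaviour at infinity. We look for it among rational curves. The
use of Theorem~\ref{ktheory}(3) for such curves is as in \cite{br}, and
rational curves with prescribed points at infinity are studied in \cite{ko}.

\begin{lem}\label{rational}
Let $(\alpha_j,\beta_j)$, $1\leq j\leq k$, be non-zero vectors in $\Z^2$ which
span $\R^2$ and have sum zero. There are $A,B\in\overline\Q^*$ and distinct
$t_1,\dots,t_k\in\overline\Q$ such that the symbol $\{l,m\}$ of
\[
m=A\prod_j(t-t_j)^{\alpha_j},\qquad l=B\prod_j(t-t_j)^{\beta_j}
\]
is torsion.
\end{lem}

\begin{proof}
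Let $\tau_j$ be the value of $f_j=m^{\beta_j}l^{-\alpha_j}$ at $t_j$, so that
\[
\tau_j=A^{\beta_j}B^{-\alpha_j}
\prod_{i\neq j}(t_j-t_i)^{\alpha_i\beta_j-\beta_i\alpha_j}.
\]
The product of the $\tau_j$ is a constant $\epsilon=\pm1$. Thus
$\tau=(\tau_1,\dots,\tau_k)$ maps the $(k+2)$-dimensional space of parameters
$(A,B,t_1,\dots,t_k)$ to the irreducible variety
$T=\{\prod_j\tau_j=\epsilon\}$ of dimension $k-1$. We show that $\tau$ is
dominant.

For general $t_j$, the forms $dm/m$ and $dl/l$ have no common zero on
$\CP^1\setminus\{t_1,\dots,t_k\}$. Indeed, a common zero at a given point
$t\in\C$ imposes two independent linear conditions on the numbers $1/(t-t_j)$,
while $t$ supplies only one parameter. A common zero at $\infty$ imposes two
linear conditions on the $t_j$.

At such a general point, take a tangent vector in the kernel of $d\tau$, and
denote differentiation along it by a dot. The form
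\[
\eta=\frac{\dot m}{m}\,\frac{dl}{l}-\frac{\dot l}{l}\,\frac{dm}{m}
\]
on $\CP^1$ is regular away from the $t_j$. Moreover
\[
\alpha_j\eta=\frac{\dot f_j}{f_j}\,\frac{dm}{m}
-\frac{\dot m}{m}\,\frac{df_j}{f_j},
\qquad
\beta_j\eta=\frac{\dot f_j}{f_j}\,\frac{dl}{l}
-\frac{\dot l}{l}\,\frac{df_j}{f_j}.
\]
Since $f_j$ is regular and non-zero at $t_j$, the form $\eta$ has at most a
simple pole there. Its residue is the value of
$(\dot f_j+\dot t_jf_j')/f_j$ at $t_j$, which is $\dot\tau_j/\tau_j=0$. So
$\eta$ is holomorphic on $\CP^1$, and hence is zero.

It follows that $\dot m=\xi(m)$ and $\dot l=\xi(l)$ for a rational vector
field $\xi$. This field is regular away from the $t_j$, because $dm/m$ and
$dl/l$ have no common zero. It is regular at $t_j$, because one of these two
forms has a simple pole there, while $\dot m/m$ and $\dot l/l$ have at most
simple poles. The tangent vector is determined by $(\dot m,\dot l)$, and hence
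by $\xi$. So the kernel of $d\tau$ has dimension at most $3$, and $d\tau$ has
rank $k-1$.

Thus the image of $\tau$ contains a dense open subset of $T$, and hence a
point whose coordinates are roots of unity. The fibre over this point is
non-empty and defined over $\overline\Q$, so it has a $\overline\Q$-point. Now
apply Theorem~\ref{ktheory}(3).
\end{proof}

\noindent
{\it Proof of Theorem $\ref{norms}$.}
We may assume that the $a_i$ are integers. Write
$\gamma_i=p_i\mu+q_i\lambda$, and apply Lemma~\ref{rational} to the $2n$
vectors $\pm a_i(q_i,-p_i)$. Let $Z$ be the curve parametrized by
$(l(t),m(t))$. As $n\geq2$, the function $m$ is not constant. By
Theorem~\ref{ktheory}(1), the curve $Z$ satisfies Theorem~\ref{main}(1). Let
$X_0$ be the component given by Theorem~\ref{main}(3).

For $\gamma=p\mu+q\lambda$ put $e_\gamma=m^pl^q$. At the two points of $\CP^1$
corresponding to $\gamma_i$, this function has orders $\pm a_i(pq_i-qp_i)$,
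and it has no zeros or poles other than these $2n$ points. Hence
\[
\deg e_\gamma=\sum_ia_i\Delta(\gamma,\gamma_i).
\]
There is a smooth projective curve which covers both $\CP^1$ and the smooth
projective model of $X_0$, and on which
$I_\gamma^2-4=(e_\gamma-e_\gamma^{-1})^2$ for all $\gamma$. Comparing degrees,
we see that $\|\gamma\|_0$ is a positive constant multiple of
$\deg e_\gamma$. This is non-zero for $\gamma\neq0$, so $X_0$ is a norm curve.
The peripheral traces have poles only above our $2n$ points, and above the two
points corresponding to $\gamma_i$ the slope with finite trace is $r_i$. By
Theorem~\ref{char}(2), the associated strict boundary slopes are exactly
$r_1,\dots,r_n$.

Finally, the polar dual of a centrally symmetric convex rational polygon is a
Minkowski sum of rational segments centred at the origin. So the norm with
that polygon as unit ball has the form $\sum_ia_i\Delta(\cdot,\gamma_i)$.
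\qed
\vspace{3mm}

\noindent
{\it Proof of Corollary $\ref{slopes}$.}
Enlarge the set so that it has at least two elements, and apply
Theorem~\ref{norms}.
\qed
\vspace{3mm}

\noindent
{\it Proof of Theorem $\ref{cross}(1)$.}
Each irreducible factor of $A_K$ which involves $l$ comes from a colouring. So
the statement follows from Proposition~\ref{alt}(1) and
Theorem~\ref{menasco}.
\qed
\vspace{3mm}

\noindent
{\it Proof of Theorem $\ref{cross}(2)$.}
We first construct the knot. Consider a link $J\cup L$, with $L$ framed, and a
homomorphism $\varphi$ from the first homology of its exterior to $\Q$ which
kills the framed longitudes of $L$. Let $\alpha$ and $\beta$ be its values on
the meridian and preferred longitude of $J$. If $(\alpha,\beta)\neq(0,0)$, we
say that these data {\em represent} $r=-\beta/\alpha\in\Q\cup\{1/0\}$. The
unknot, with $L$ empty, represents $0$.

Let $d\in\{1,2\}$ and $f\in\{0,\pm1\}$. Give $J$ the framing $f$ and add it to
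$L$. Take as the new $J$ a small unknot which links the old one $d$ times and
does not link the other components. Such a step adds one component and at most
five crossings. We extend $\varphi$ by keeping its values on the old
meridians. The new values are then
\[
(\alpha',\beta')=\bigl(-(\beta+f\alpha)/d,\;d\alpha\bigr),
\]
so the step replaces $r$ by $d^2/(f-r)$. Each of the maps
\[
r\mapsto-1/r,\qquad r\mapsto4^{\pm1}r,\qquad r\mapsto r\pm1
\]
is a composition of at most two steps.

If the integer $a$ has $k$ digits in base $4$, we can pass from $r$ to $r+a$
by dividing by $4^k$ and then alternately multiplying by $4$ and adding a
signed digit. This takes $O(\log(2+|a|))$ steps. Now let
$p/q=[b_0;b_1,\dots,b_h]$ be the continued fraction expansion. Starting from
$0$, we reach $p/q$ by adding the integers $(-1)^ib_i$ for $i=h,\dots,0$, with
the map $r\mapsto-1/r$ between consecutive additions. We have $|b_0|\leq|p|$,
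$b_1\cdots b_h\leq q$ and $h=O(\log2q)$. So $p/q$ is represented after
$O(\log(|p|+q))$ steps.

Scale $\varphi$ so that it takes integer values and $\alpha>0$, and choose
$u\in F$ with $u^\alpha=m$. The representation
$\diag(u^{\varphi},u^{-\varphi})$ satisfies the hypothesis of
Proposition~\ref{surgery} with $l=u^\beta$, and $l^qm^p=1$. By that
proposition and Theorem~\ref{cross}(1), there is a hyperbolic alternating knot
with $O(\log(|p|+q))$ crossings whose $A$-polynomial vanishes on the
irreducible curve $l^qm^p=1$. By Theorem~\ref{char}(3), $p/q$ is a boundary
slope. It is strict, because a fibre has slope $0$.

The lower bound is a standard application of normal surface theory. Suppose
$K$ has boundary slope $p/q\neq0$, and take a diagram with $c=c(K)$ crossings
and writhe $w$. The diagram gives a triangulation of the exterior with $O(c)$
tetrahedra, in which $\mu$ and the blackboard longitude $\lambda+w\mu$ are
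edge paths meeting once. These two curves cut the boundary torus into a
square. Attach a collar, regarded as the product of this square with an
interval. Divide the outer square by a diagonal, and triangulate the side
faces and then the $3$-cell by coning. We obtain a triangulation with $t=O(c)$
tetrahedra which has one vertex on the boundary, and in which $\mu$ and
$\lambda+w\mu$ are edges.

An essential surface of slope $p/q$ is isotopic to a normal surface. For a
triangulation with one vertex on the boundary, every slope of a normal surface
is the slope of a vertex normal surface \cite[Section 3]{js}. The normal
coordinates of a minimal vertex surface are at most $2^{7t-1}$
\cite[Lemma 6.1]{hlp}. Counting intersections with the two edges gives
$q\leq2^{7t+1}$ and $|p-wq|\leq2^{7t+1}$. Since $|w|\leq c$, we conclude that
$\log(|p|+q)=O(c)$.
\qed

\section{Examples\label{secex}}

We apply Theorem~\ref{main} to some explicit curves, and compare the results
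with those of \cite{ims1}.

\subsection{The line}

On the line $1+l+m=0$ we have $\{-l,-m\}=\{1+m,-m\}=0$, so $\{l,m\}$ is
torsion. Hence $1+l+m$ divides the $A$-polynomial of a hyperbolic alternating
knot. The points $m=0$, $-1$ and $\infty$ give the slopes $0$, $1/0$ and $-1$.
The norm of $p\mu+q\lambda$ is proportional to $|p|+|q|+|p+q|$, and the unit
ball is a hexagon.

\subsection{Binomials}

Let $p/q$ be a reduced fraction with $q>0$, and let $\zeta$ be a root of
unity. On the curve $l^qm^p=\zeta$ we have $q\{l,m\}=\{\zeta,m\}-p\{m,m\}$.
This is torsion, since $\{m,m\}=\{-1,m\}$. So there is a hyperbolic
alternating knot with a curve of characters on which $p\mu+q\lambda$ has
constant eigenvalue $\zeta$, while the trace of the meridian varies. In
particular, at an ideal point both the rational slope and the limiting root of
unity can be prescribed.

\subsection{Norm curves with two slopes}

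The norm curve of the figure eight knot has slopes $\pm4$. It is the example
given in \cite{ims1} for the second alternative of their Theorem~1, in which
there are exactly two strict boundary slopes
$\pm\|\lambda\|_0/\|\mu\|_0$. Let $(l_0,m_0)$ be its eigenvalue pair, and let
$a$ and $b$ be positive integers. The symbol $\{l_0^a,m_0^b\}=ab\{l_0,m_0\}$
is torsion. So there is a hyperbolic alternating knot with a norm curve whose
slopes are $\pm4a/b$, and on which $\|\lambda\|_0/\|\mu\|_0=4a/b$. That
alternative therefore occurs with every positive rational value of the ratio.

When $4a<b$, these two slopes differ by less than $2$. So the lower bound of
Culler and Shalen \cite{cs} for the diameter of the set of boundary slopes of
a knot does not hold for the slopes of each norm curve separately.

Finally, take two finite slopes $r_i=p_i/q_i$, with $q_i>0$, in
Theorem~\ref{norms}. Then
\[
\frac{\|\gamma_1\|_0}{q_1\|\mu\|_0}
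=\frac{a_2q_2}{a_1q_1+a_2q_2}\,|r_1-r_2| .
\]
By \cite[Corollary 4]{ims1}, the left side is a strict lower bound for the
diameter $|r_1-r_2|$. Letting $a_1/a_2$ tend to zero, we see that this bound
is best possible, even among hyperbolic alternating knots.

\end{document}
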